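\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{times,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{problem}{Problem}
\newcommand{\Sing}{\operatorname{Sing}}

\begin{document}

\title{Optimal Morse Matchings on Cylinders:\\ Zeeman's Conjecture Is Equivalent to the\\ Stable Andrews--Curtis Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A contractible $2$-complex need not admit a Morse matching with a single critical simplex, no matter how it is triangulated. Zeeman conjectured that its product with an interval always does. This conjecture implies both the Poincar\'e conjecture and the stable Andrews--Curtis conjecture. A converse has been known since the 1980s, but only for the restriction of Zeeman's conjecture to special polyhedra.

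Here, we remove this restriction. Using the Poincar\'e theorem, we prove that Zeeman's conjecture, for arbitrary $2$-complexes, is equivalent to the stable Andrews--Curtis conjecture. We also prove it unconditionally for every contractible $2$-complex that embeds in a $3$-manifold. Finally, we show that it is undecidable whether a given $3$-complex has a subdivision admitting a Morse matching with at most a given number of critical simplexes.
\end{abstract}

\noindent
{\bf Keywords}: discrete Morse theory, collapsibility, Zeeman's conjecture, Andrews--Curtis conjecture, special polyhedra, undecidability, computational topology

\section{Introduction}

Discrete Morse theory~\cite{Forman} replaces a simplicial complex by a homotopy equivalent complex with one cell for each critical simplex of a Morse matching. Optimal matchings, those with the fewest critical simplexes, are therefore a natural combinatorial tool for recognizing spaces. In the best case only one simplex is critical. The complex is then collapsible, and the matching certifies that it is contractible.

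The cost of this tool is well studied. Finding an optimal matching is NP-hard~\cite{JP}. Burton, Lewiner, Paix\~ao and Spreer~\cite{BLPS} proved that minimizing the number of critical triangles of a $2$-complex is $W[P]$-complete, even for complexes in $\mathbb{R}^3$, and that it is fixed-parameter tractable in the treewidth. Later work treats approximation~\cite{BR}, collapsibility in $\mathbb{R}^3$~\cite{PT} and the exact dependence on the treewidth~\cite{PV}.

Much less is known about the expectation that motivates these computations, namely that the optimum reflects the simple homotopy type. For a fixed space it does not: the dunce hat is contractible, yet each of its triangulations needs three critical simplexes (see~\cite{FMS} for a recent way to measure such defects). Zeeman~\cite{Zeeman} noticed that this defect disappears after multiplying by an interval $I$. He conjectured that $K\times I$ has a collapsible triangulation for every contractible $2$-complex $K$. This would imply the Poincar\'e conjecture, since proved by Perelman (see~\cite{MT}), and the stable form of the Andrews--Curtis conjecture~\cite{AC} on presentations of the trivial group.

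The closest earlier results concern \emph{special} polyhedra, which have only generic singularities and whose strata are cells. Gillman and Rolfsen~\cite{GR} showed that Zeeman's conjecture for special polyhedra that embed in $3$-manifolds is equivalent to the Poincar\'e conjecture. Matveev~\cite{Matveev87} showed that for the remaining special polyhedra it is equivalent to the stable Andrews--Curtis conjecture. For general contractible $2$-complexes, Cohen~\cite{Cohen75} proved that $K\times I^6$ is collapsible, and Cohen, Metzler and Sauermann~\cite{CMS} analyzed a restricted kind of collapse of $K\times I$. Kreher and Metzler~\cite{KM} proved that a complex satisfying the stable Andrews--Curtis conjecture can be \emph{enlarged} to one satisfying Zeeman's. To our knowledge it remained open whether non-generic singularities give an obstruction of their own; see~\cite{MR} for a survey. In higher dimensions the analogous conjecture is false~\cite{Cohen77}.

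Our first main result shows that there is no further obstruction: \emph{Zeeman's conjecture is equivalent to the stable Andrews--Curtis conjecture} (Theorem~\ref{thm:main}). Our second main result is unconditional: \emph{Zeeman's conjecture holds for every contractible $2$-complex that embeds in a $3$-manifold}, and in particular for all contractible $2$-complexes in $\mathbb{R}^3$ (Theorem~\ref{thm:thick}).

Both rest on one local construction, the \emph{pleat} (Lemma~\ref{lem:pleat}). It collapses $K\times I$ onto another product $K'\times I$, in which a singular point of $K$ has been split into several. The interval factor survives, so the construction can be repeated. We use it first to simplify the singularities of $K$ and then to carry out Andrews--Curtis moves. The reduction leaves pieces with boundary, so we need relative versions of the theorems of Gillman--Rolfsen and Matveev. We prove these directly.

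Finally, we return to optimal matchings. For a class of $2$-complexes $Q$ that represents every Andrews--Curtis class of presentations, we determine the numbers of critical simplexes that occur on subdivisions of $Q\times I$ with one critical vertex and no critical tetrahedron (Theorem~\ref{thm:morse}). It follows that optimizing Morse matchings over all subdivisions of a $3$-complex is undecidable (Theorem~\ref{thm:undec}).

\section{Preliminaries}

\paragraph*{Polyhedra and links}
We work with compact polyhedra and piecewise linear maps~\cite{RS}. A \emph{$2$-complex} is a polyhedron of dimension at most two. It is \emph{thickenable} if it embeds in a $3$-manifold. Each of its points has a neighborhood that is the cone $C\Lambda$ over a graph $\Lambda$, the \emph{link}, which we consider up to subdivision. The edges of $\Lambda$ correspond to the \emph{sheets} at that point, and a node of degree $k$ corresponds to a \emph{line} along which $k$ sheets meet. We write $\Sigma\Lambda$ for the suspension, $\theta_k$ for the graph with two nodes joined by $k$ edges, and $\theta=\theta_3$.

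\paragraph*{Collapses and Morse matchings}
A \emph{Morse matching} on a simplicial complex is a matching in its Hasse diagram whose reversal creates no directed cycle. Unmatched simplexes are \emph{critical}, and $(c_0,c_1,\dots)$ lists their numbers by dimension. We write $X\searrow Y$ if the polyhedron $X$ collapses to $Y$, and call $X$ \emph{collapsible} if it collapses to a point. If $X\searrow Y$ and $\dim X\le 2$, we call $X$ an \emph{expansion} of $Y$. We use the following standard facts~\cite{Whitehead,RS}.
\begin{enumerate}
\item[(F1)] If $X\searrow Y$, every triangulation of the pair has a stellar subdivision that collapses simplicially, and further stellar subdivisions preserve this. Hence $X$ is collapsible if and only if some subdivision has a Morse matching with one critical simplex.
\item[(F2)] A collapsible polyhedron collapses to any of its points. A regular neighborhood of $Y$ collapses to $Y$.
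\item[(F3)] If a subpolyhedron $W\subset X\times I$ meets each $\{x\}\times I$ in a nonempty interval, then $X\times I\searrow W$. We call this a \emph{vertical} collapse.
\item[(F4)] A simplicial map is a product projection over any convex cell in the interior of a simplex of its target.
\end{enumerate}

\paragraph*{The two conjectures}
A $2$-complex $K$ has the \emph{Zeeman property} if $K\times I$ is collapsible. Zeeman's conjecture states that every contractible $2$-complex has this property.

The \emph{stable Andrews--Curtis moves} on a finite presentation, whose relators $r_i$ are elements of the free group, are the following:
\begin{enumerate}
\item[(1)] replace $r_i$ by its inverse, by a conjugate, or by $r_ir_j$ with $j\ne i$;
\item[(2)] add or remove a generator $x$ together with a relator $xw$, where $x$ occurs nowhere else.
\end{enumerate}
The stable Andrews--Curtis conjecture states that these moves turn every balanced presentation of the trivial group into the empty presentation. A \emph{$3$-deformation} is a sequence of collapses and inverse collapses through polyhedra of dimension at most three.

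\begin{theorem}[\cite{Wright}]\label{thm:wright}
Two presentation complexes are related by a $3$-deformation if and only if the presentations are related by stable Andrews--Curtis moves.
\end{theorem}

\paragraph*{Collapsible maps}
Following Cohen~\cite{Cohen67}, a surjective map is \emph{collapsible} if all its point preimages are collapsible. The next lemma belongs to his theory; we include a proof in Appendix~\ref{app:maps}.

\begin{lemma}\label{lem:maps}
If $f\colon X\to Y$ is a collapsible map and $Y$ is collapsible, then $X$ is collapsible. Hence compositions of collapsible maps are collapsible, and every collapse $X\searrow Y$ gives a collapsible retraction.
\end{lemma}

To \emph{crush} a collapsible subpolyhedron $Z\subset K$ is to replace a regular neighborhood of $Z$ by the cone over its frontier. We denote the result by $K/Z$. In a derived neighborhood, send the vertices of $Z$ to the apex and extend simplicially. The point preimages are $Z$ and cones, so this is a collapsible map $K\to K/Z$. If $K'$ is an expansion of $K$, then $K'/Z$ is an expansion of $K/Z$, since the same cells can be removed through the same free faces.

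\paragraph*{Domination}
We say that $K$ \emph{dominates} $L$, and write $K\succeq L$, if there is a collapsible map $K\times I\to L\times I$. We add ``rel $H$'' if the map is the identity on $H\times I$ for a common subpolyhedron $H$. In that case the relation persists when anything is attached along $H$, so domination can be established locally. It is transitive, and it holds if $K$ collapses or can be crushed to $L$. By Lemma~\ref{lem:maps},
\[
\text{if $K\succeq L$ and $L$ has the Zeeman property, then so does $K$.}
\]

The Zeeman property also passes from $K_1$ and $K_2$ to a one-point union $K_1\vee K_2$. Indeed, its product with $I$ collapses vertically to the one-point union of $K_1\times[0,\frac12]$ and $K_2\times[\frac12,1]$, and (F2) applies. In a contractible $2$-complex, every point with disconnected link is a cut point. Cutting a triangulation at all such vertices leaves single edges and contractible pieces with connected links, which we call \emph{blocks}. It suffices to prove the Zeeman property for the blocks.

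\section{Simplifying the singularities}

We begin with the gadget that will replace the neighborhood of a singular point.

\begin{definition}[Chains]
Let $F$ be a finite set. Let $A_0,\dots,A_m$ be graphs, each with a marked point, or \emph{foot}, for every $f\in F$; feet may coincide. String together $CA_0,\Sigma A_1,\dots,\Sigma A_{m-1},CA_m$ by identifying consecutive apexes. The feet of each $f\in F$ span a path from the base of the first cone to the base of the last. Attach a rectangle to this path along one of its sides. The result is the \emph{chain} $[A_0,\dots,A_m]$.
\end{definition}

Write $A|B$ for the graph made of disjoint copies of $A$ and $B$ and, for each $f$, an edge joining the two feet of $f$. The links at the junctions of a chain are the graphs $A_{i-1}|A_i$. The two bases and the unattached sides of the rectangles form its \emph{boundary} $A_0|A_m$. In particular, $[A,B]$ is the cone over $A|B$. We write $*$ for a one-point graph, so $[A,*,B]$ is a neighborhood of a line segment, and crushing the segment gives $[A,B]$.

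\begin{lemma}[Pleat]\label{lem:pleat}
Let $S\subset A$ and $T\subset B$ be nonempty trees containing all the feet. Then
\[
[A,B]\ \succeq\ [A,T,S,B]\ \succeq\ [A,S,B]\ \succeq\ [A,*,B]\qquad\text{rel } A|B.
\]
\end{lemma}

\begin{figure}[h]
\[
\begin{array}{cccc|cccc}
A&A&A&A&T&T&\cdot&B\\
A&\cdot&\cdot&\cdot&\cdot&T&\cdot&B\\
A&\cdot&S&S&T&T&\cdot&B\\
A&\cdot&S&\cdot&\cdot&\cdot&\cdot&B\\
A&\cdot&S&S&B&B&B&B
\end{array}
\]
\caption{The fibers that remain over the unit squares of $D$. Dots mark the two notches.}
\label{fig:pleat}
\end{figure}

\begin{proof}
The second relation crushes $\Sigma T$. The third comes from the projection of $\Sigma S$ onto an interval. We prove the first.

Take $I=[0,5]$ and $D=[-4,4]\times I$. Let $\varphi\colon CA\cup CB\to[-4,4]$ be the conical map with value $-4$ on $A$, $0$ at the apex and $4$ on $B$. The product $[A,B]\times I$ consists of the \emph{trunk} $(CA\cup CB)\times I$, which $\varphi\times\mathrm{id}$ maps onto $D$, and of one \emph{box} $D\times[0,1]$ for each $f\in F$, attached along $D\times\{0\}$. Define two notches
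\[
U_1=(-3,-2)\times[0,4)\ \cup\ (-3,1)\times(3,4),\qquad
U_2=(2,3)\times(1,5]\ \cup\ (-1,3)\times(1,2).
\]
Their complement $D'$ in $D$ is a disc. We collapse in three steps.

(i) From each box remove $(U_1\cup U_2)\times(0,\frac12)$. This is possible because each notch opens onto the bottom or top of $D$. Afterwards nothing is attached to the trunk over the notches.

(ii) By vertical collapses, reduce the fibers of the trunk from $A$ to $S$ over $(-3,0)\times[0,4)$, and from $B$ to $T$ over $(0,3)\times(1,5]$. The boxes do not interfere, because all feet lie in $S$ and $T$.

(iii) Remove the trunk over $U_1$ as follows. The part over $(-3,-2)\times[0,4)$ collapses vertically. The rest has closure $E\times[3,4]$, where $E$ is the union of a cone over $S$ and a cone over $T$ with a common apex. It is attached to what remains along $E\times\{3,4\}$ and along $T\times[3,4]$ at $\varphi=1$. Now $E$ collapses to the cone over $T$, and this cone collapses to its base because $T$ is a tree. Multiplying by $[3,4]$ gives the required collapse. Treat $U_2$ symmetrically.

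The line $\varphi=0$ cuts $D'$ into a row of four discs. The remaining fibers over them are $A,T,S,B$, in this order, and they shrink to a point over the three cuts (Figure~\ref{fig:pleat}). Choose a homeomorphism $h\colon D'\to D$ that fixes the left and right sides and takes the four discs to four consecutive rectangles of full height. It is covered by a homeomorphism from the remaining trunk onto $(CA\cup\Sigma T\cup\Sigma S\cup CB)\times I$.

What remains of a box is the $3$-ball $D'\times[0,\frac12]\cup D\times[\frac12,1]$. It meets the union of the trunk and $(A|B)\times I$ in an annulus in its boundary, made of $D'\times\{0\}$, $D\times\{1\}$ and the left and right faces. Use $h$ on the first of these and the identity on the others. This extends over the two complementary discs, and then over the ball, to a homeomorphism onto $D\times[0,1]$. Thus we have collapsed $[A,B]\times I$ onto a copy of $[A,T,S,B]\times I$, keeping $(A|B)\times I$ fixed.
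\end{proof}

For example, the vertex of the dunce hat has link $A|B$, where $A$ and $B$ are circles and $|F|=1$. The chain $[A,*,B]$ has a free edge, through which the only $2$-cell collapses. This recovers Zeeman's original observation.

If $A$ and $B$ are connected, the three replacements of Lemma~\ref{lem:pleat} preserve thickenability. Indeed, for $A|B\subset S^2$ there is then a circle that separates $A$ from $B$ and crosses each edge of $F$ once. So $A,T,S,B$ can all be drawn in a disc, with legs from their feet to the same boundary points. Coning at the junctions embeds each chain in $D^2\times I$ with the given boundary.

\begin{definition}[Reduced complex]
A $2$-complex $K$ is \emph{reduced} if every link is $K_4$ or $\theta_k$ with $k\ge2$. Its \emph{singular set} $\Sing(K)$ consists of the points whose link is not a circle. The components of $K\setminus\Sing(K)$ are its \emph{regions}.
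\end{definition}

\begin{theorem}\label{thm:reduce}
For every contractible $2$-complex $K$ there are finitely many contractible reduced $2$-complexes such that $K$ has the Zeeman property if all of them do. If $K$ is thickenable, they can be chosen thickenable.
\end{theorem}

The proof is in Appendix~\ref{app:reduce}. Its first step, which lowers the degrees in the links, resembles reductions used to test thickenability~\cite{FT}. A reduced complex need not be special, because its singular set may be disconnected. We will remove its singular components one at a time.

\begin{lemma}\label{lem:core}
Let $K$ be contractible and reduced. There is a component $G$ of $\Sing(K)$ such that the union $P$ of a regular neighborhood of $G$ and the adjacent disc regions is contractible. Moreover, $K=P\cup K_1\cup\dots\cup K_m$ with $m\ge0$, where the $K_j$ are disjoint and $K_j\cap P$ is a circle $c_j$. Each complex $\hat K_j$, obtained from $K_j$ by attaching a disc to $c_j$, is contractible and reduced.
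\end{lemma}

\begin{proof}
The singular set is nonempty, as no closed surface is contractible. Form the union described above for each of its components. What remains of $K$ consists of compact surfaces other than discs. All these pieces meet along circles, and their adjacency graph is a tree because $H_1(K)=0$.

Let one of the circles $c$ separate $K$ into $K'$ and $K''$. By Mayer--Vietoris, $H_1(c)\cong H_1(K')\oplus H_1(K'')$. So one side has $H_1=0$, and the inclusion of $c$ into the other side is an isomorphism on $H_1$. That other side therefore retracts onto $c$. Direct each edge of the tree towards the side with $H_1=0$, and let $P$ be a sink. Then $P$ is a retract of $K$ and hence contractible, so it is not one of the surfaces. Finally, $\bigvee_j\hat K_j\simeq K/P\simeq K$, so every $\hat K_j$ is contractible.
\end{proof}

We call $P$ a \emph{core} of $K$. It collapses onto the union $P_0$ of $G$ and the disc regions.

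\section{Untwisted cores}

The next definition covers all cores whose singular set is not a circle, as well as the complexes that we will build from them.

\begin{definition}[Admissible complex]\label{def:adm}
A connected $2$-complex $Q$ is \emph{admissible} if the following hold.
\begin{enumerate}
\item Every link is an arc, a circle, $\theta$, $K_4$, or a circle with a pendant edge. Points of the last two kinds are called \emph{vertices} and \emph{tips}, respectively.
\item The points of the last three kinds form a connected graph $\Sing(Q)$ with at least one vertex. Its edges are the \emph{triple lines}.
\item Every region, that is, every component of $Q\setminus\Sing(Q)$, is homeomorphic to an open disc, a closed half-plane, or a half-open annulus.
\end{enumerate}
The boundary circles of the annuli are the \emph{holes} of $Q$. If all regions are open discs, $Q$ is \emph{special}.
\end{definition}

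The graphs $\theta$ and $K_4$ embed in the sphere in only one way. We call their faces \emph{chambers}. At a vertex, the sheets correspond to the pairs, and the lines to the triples, of the four chambers. Each sheet lies between two chambers, its \emph{sides}. If the boundary of a disc or annular region $R$ contains no tip, we can follow a side of $R$ along $\Sing(Q)$ once around $R$. We call $R$ \emph{twisted} if we come back on the other side, and we call $Q$ \emph{twisted} if it has a twisted disc region. Since discs in $3$-manifolds are two-sided, a thickenable complex is not twisted.

The following lemma is a relative form of the theorem of Gillman and Rolfsen~\cite{GR}. Its proof uses branchings in the sense of Benedetti and Petronio~\cite{BP}, who also obtain them by local moves.

\begin{lemma}\label{lem:untwisted}
Let $P$ be an admissible core that is not twisted. Then there is a collapsible map from $P\times I$ onto a $3$-ball $W$ that is the identity on the annuli $c_j\times I$, and these annuli lie in $\partial W$.
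\end{lemma}

\begin{proof}
The orientations of the spheres containing the links form a double cover of $\Sing(P)$, with class $\omega\in H^1(\Sing(P);\mathbb{Z}_2)$. Such an orientation and a direction along the boundary of a region together select a side of the region. Hence a region is twisted exactly if $\omega$ is nonzero on its boundary. Since $P_0$ is contractible, the boundaries of the disc regions span $H_1(\Sing(P);\mathbb{Z}_2)$. So $\omega=0$, and no region is twisted.

Choose a lower and an upper side for every region. Write $a\to b$ if a sheet has lower side $a$ and upper side $b$. A triple line is \emph{cyclic} if its three chambers form a directed cycle. We first remove all cyclic lines.

\emph{Separating cyclic lines.} Suppose that two cyclic lines $abc$ and $abu$ meet at a vertex. Up to renaming, $a\to b\to c\to a$, $b\to u\to a$ and $c\to u$. The other two lines are then not cyclic. Write the link as $A|B$, where $A$ and $B$ are the opposite edges $bc$ and $au$, and pleat to $[A,B,A,B]$. This gives three vertices with the same chambers as before. The line $abc$ now ends at the first of them and $abu$ at the third. Orient the two new bigon regions by $a\to u$ and $c\to b$. The four new lines are ordered $a\to b\to u$, $c\to a\to u$, $c\to a\to b$ and $c\to b\to u$, and none is cyclic. So we may assume that each vertex meets at most one end of a cyclic line.

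\emph{Removing a cyclic line.} A cyclic line $e=abc$ now joins distinct vertices with chambers $abcu$ and $abcd$. The chamber $u$ is a source or a sink, since otherwise its vertex would have a second cyclic line. Let $P'$ result from the $2$--$3$ move on $e$. It has three new vertices $udab$, $udbc$, $udca$ around a new triangular region $ud$. Orient this region so that $u$ remains a source or a sink. Then no new line is cyclic.

We check that $P\succeq P'$. The new point of $P/e$ has the triangular prism as its link. Write this link as $A|B$, where $B$ is the edge $ab$ and $A$ is the $4$-cycle with edges $uc,ac,dc,bc$. Let $S$ be $A$ without the edge $uc$, and let $e'$ be the line $udc$ of $P'$. In $P'/e'$ the region $ud$ is a bigon, with the sheets $ua,da$ attached to one side and $ub,db$ to the other. This is exactly the complex obtained from $P/e$ by replacing $[A,B]$ with $[A,S,B]$. Two applications of Lemma~\ref{lem:pleat} give $P\succeq P/e\succeq P'/e'\succeq P'$.

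\emph{Collapsing to a manifold.} We may now assume that no line is cyclic, so the chambers at every vertex are linearly ordered. Take $I=[0,3]$ and give these chambers the heights $0,1,2,3$ in order. Along each triple line, interpolate the heights of its three chambers linearly. Near $\Sing(P)$ each region now carries two functions $\lambda<\mu$, the heights of its lower and upper side. Extend them over the region with $0\le\lambda<\mu\le3$, and with values $0$ and $3$ on the holes. Let $W\subset P\times I$ be the closure of the union of the sets $\{\lambda\le t\le\mu\}$. Its vertical fibers are intervals, so $P\times I\searrow W$.

We claim that $W$ is a $3$-manifold. This is clear over the regions. Over a triple line with heights $h_0<h_1<h_2$, a cross-section is a rectangle with two further rectangles attached along the parts $[h_0,h_1]$ and $[h_1,h_2]$ of one side. This is a disc. At a vertex, the sheets present at a non-integer height $t$ separate the chambers below $t$ from those above, so they form a cycle in $K_4$. The link in $W$ is then a sphere. At heights $0$ and $3$ the link is a cone over a cycle. At heights $1$ and $2$ it consists of two such cones meeting in an arc. In both cases it is a disc.

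Thus $W$ is a compact contractible $3$-manifold, and so it is a ball by the Poincar\'e theorem.
\end{proof}

\section{Twisted cores}

Call two $2$-complexes \emph{crush equivalent rel $H$} if they are related by a sequence of crushes and inverse crushes of collapsible subpolyhedra disjoint from $H$. In this section we prove the following.

\begin{theorem}\label{thm:twisted}
Let $Q$ be a twisted admissible complex and let $H$ be the union of its holes. If $L$ is crush equivalent to $Q$ rel $H$, then $Q\succeq L$ rel $H$.
\end{theorem}

We first show that $Q$ dominates all its expansions, and then that a suitable expansion dominates $L$. Using a twisted region to change sides is an idea from Matveev's work~\cite{Matveev87,MatveevBook}. Performing all necessary expansions in advance follows Kreher and Metzler~\cite{KM}. All dominations in this section are rel $H$.

\subsection{Fins and walls}

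For a tree $\gamma\subset Q$, let $Q_\gamma$ be $Q$ with the \emph{fin} $\gamma\times[0,1]$ attached along $\gamma\times\{0\}$. An ambient isotopy of $\gamma$ does not change $Q_\gamma$, and shortening $\gamma$ is a collapse.

An embedded arc $\gamma$ in an admissible complex is \emph{generic} if it avoids vertices, tips and free edges, ends in regions, and meets $\Sing(Q)$ in a finite nonempty set of \emph{crossings}, at each of which it passes from one sheet into another. Then $Q_\gamma$ is admissible again. The crossings become vertices, the ends become tips, the fin is a half-plane region, and cutting the old regions along $\gamma$ preserves condition 3 of Definition~\ref{def:adm}. A crossing is \emph{terminal} if $\gamma$ ends just after it, in the \emph{exit sheet}. A \emph{wall} is a fin over a small tripod transverse to a triple line. The link of its center is $K_{3,3}$.

We have four local moves. The first two follow directly from Lemma~\ref{lem:pleat}.

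\paragraph*{Merging}
A crossing or a wall can be merged into a neighboring vertex or wall by crushing the segment of the triple line between them. This can be undone, since $[A,B]\succeq[A,*,B]$ and both $K_4$ and $K_{3,3}$ stay connected when a node is deleted.

\paragraph*{Zigzags}
Let $\gamma$ cross a triple line $e$. The nodes of the link of the crossing in $Q_\gamma$ are the directions $e^\pm$ and $\gamma^\pm$. Take the edges $A=e^-\gamma^-$ and $B=e^+\gamma^+$. In $[A,B,A,B]$ the paths $e$ and $\gamma$ bound the two bigons and cross at each of the three junctions. So one crossing can be replaced by three, which advance along $e$ in a direction of our choice.

\medskip
The other two moves are proved in Appendix~\ref{app:moves}.

\begin{lemma}[Copying]\label{lem:copy}
A wall can be replaced by two parallel walls. On a triple line next to a vertex, one can create a fin over a short arc that crosses between any two prescribed sheets. In both cases the old complex dominates the new one.
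\end{lemma}

\begin{lemma}[Sliding]\label{lem:slide}
Let $v$ be a point of a $2$-complex $Q$ whose link $\Lambda$ has maximum degree three. Let $\gamma$ be an arc or a tripod whose branches leave $v$ through interior points $q,p_1$ (and $p_2$) of edges of $\Lambda$, and assume that the branch through $q$ ends shortly after $v$. Let $w$ be a node with edges $a,b,c$, where $q\in a$ and no $p_i$ lies between $q$ and $w$.

Suppose that $w$ is a trivalent node of a $\theta$-subgraph of $\Lambda$ whose strand beginning with $b$ contains some $p_i$. Then $Q_\gamma\succeq Q_{\gamma'}$, where $\gamma'$ differs from $\gamma$ only in that its short branch leaves through a point of $b$ next to $w$.
\end{lemma}

\begin{lemma}\label{lem:three}
The following changes are dominations.
\begin{enumerate}
\item[(a)] A terminal crossing at which $\gamma$ leaves a region $R$ moves along the boundary of $R$ past a vertex. The chamber between $R$ and the exit sheet stays the same.
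\item[(b)] A wall moves past a vertex onto any of the other three lines.
\item[(c)] A terminal crossing next to a wall changes its exit sheet, and the wall disappears.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a) and (b), name the nodes of $K_4$ as $1,2,3,4$, and merge the crossing or wall from line $1$ into the vertex. In (a) the arc arrives in the sheet $12$ and exits in $13$. In (b) the tripod meets $12$, $13$ and $14$.

For (c), merge the crossing into the wall, and regard the wall as part of $Q$. Then $\Lambda=K_{3,3}$ consists of three paths $nh_is$, one for each sheet, and a node $h$ adjacent to $h_1,h_2,h_3$. The arc arrives in $nh_1$ and exits in $nh_2$.

Now apply Lemma~\ref{lem:slide} as follows.
\[
\begin{array}{c|ccc|l}
 & a & w & b & \text{strands of $\theta$, beginning with $b$, $a$, $c$}\\ \hline
\text{(a)} & 13 & 3 & 23 & 321,\quad 31,\quad 341\\ \hline
\text{(b)} & 12 & 2 & 23 & 231,\quad 21,\quad 241\\
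 & 14 & 4 & 34 & 431,\quad 41,\quad 421\\ \hline
\text{(c)} & nh_2 & h_2 & h_2s & h_2sh_1n,\quad h_2n,\quad h_2hh_3n\\
 & h_2s & s & sh_3 & sh_3nh_1,\quad sh_2hh_1,\quad sh_1
\end{array}
\]
In (a) the arc now meets $12$ and $23$, which again bound the chamber $123$, and we unmerge it onto line $2$. In (b) the tripod meets $13,23,34$, and we unmerge it onto line $3$. In (c) the arc exits in the third sheet, and we collapse the wall.
\end{proof}

\subsection{Realizing all expansions}

Let $Q^{\mathrm w}$ denote an admissible complex $Q$ with one wall attached. By Lemma~\ref{lem:three}(b) and the connectivity of $\Sing(Q)$, the wall can be moved anywhere.

\begin{lemma}\label{lem:wall}
If $Q$ is twisted, then $Q\succeq Q^{\mathrm w}$.
\end{lemma}

\begin{proof}
Let $R$ be a twisted disc region. We may assume that it is not the only region. Otherwise, pleat a vertex to $[A,B,A,B]$ with $A,B$ opposite edges; this adds two regions and keeps $R$ twisted. As $\Sing(Q)$ is connected, some triple line $e$ then has a sheet $1$ in $R$ and a sheet $2$ outside $R$. Call its remaining sheet $3$.

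By Lemma~\ref{lem:copy} and a zigzag, create a fin whose base starts in sheet $2$, enters $R$ at a point $y$ of $e$, and returns to sheet $2$ nearby. Move the terminal crossing once around the boundary of $R$, until it approaches $y$ from the other direction. This uses only isotopies and Lemma~\ref{lem:three}(a). No tip is met, because the base starts outside $R$. Since $R$ is twisted, the exit sheet is now $3$. Since $R$ is a disc, we can shorten the base by an isotopy so that it cuts a small bigon off $R$.

The base is a triple line with three sheets: the bigon, the rest of $R$, and the fin. Use Lemma~\ref{lem:copy} to create a second fin that crosses this line from the rest of $R$ into the first fin. Then crush the closed bigon. The link of the new point consists of a graph $\theta$ from $Q$, an edge from sheet $2$ to sheet $3$, and an edge from sheet $1$ to the middle of that edge. These two edges form the tripod of a wall. The parts of the fins outside the new cone collapse away, leaving $Q^{\mathrm w}$.
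\end{proof}

\begin{lemma}\label{lem:fin}
If $Q$ is admissible and $\gamma$ is a generic arc, then $Q^{\mathrm w}\succeq(Q_\gamma)^{\mathrm w}$.
\end{lemma}

\begin{proof}
We keep one wall in reserve and move it aside whenever it is in the way. By Lemma~\ref{lem:copy} and Lemma~\ref{lem:three}(b) and (c), we can then change the exit sheet of a terminal crossing at any time.

We build $\gamma$ one crossing at a time. Lemma~\ref{lem:copy} and an isotopy give the part up to and just beyond the first crossing. Suppose that we have built it just beyond a crossing $y$, and let $\delta$ be the subarc from $y$ to the next crossing $x$. Ignoring the short end already built, $\delta$ is a proper arc in a region $R$ of the current complex. By condition 3 of Definition~\ref{def:adm}, it cuts off a disc whose remaining boundary is a path $\beta$ from $y$ to $x$ along the singular set.

Make a zigzag at $y$ in the direction of $\beta$, and cut the arc back to just beyond the second of the three crossings. Now move this terminal crossing along $\beta$ to $x$, dragging the arc behind it inside the disc. Along triple lines this is an isotopy, and at vertices we use Lemma~\ref{lem:three}(a). These moves are local, so it does not matter if $\beta$ runs along an earlier part of the same fin.

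It remains to pass a tip, where $\beta$ runs around the end of the base $\ell$ of an older fin. Say that our arc arrives from the left of $\ell$. Change its exit sheet so that it continues on the right of $\ell$. Make a zigzag directed away from the tip, and keep only its first two crossings. Then collapse a thin notch of the older fin along $\ell$, so that $\ell$ ends between these two crossings. Up to a homeomorphism supported near the tip, our arc now runs around the tip and crosses $\ell$ from the right, as required.

On arrival at $x$, the new part of the arc is isotopic to $\delta$. Finally, we choose the exit sheet prescribed by $\gamma$.
\end{proof}

Every expansion is a sequence of attachments of fins over arcs or points. These can be \emph{lifted} through a collapsible map $\rho\colon K\to L$ of $2$-complexes. Given $\gamma\subset L$, make $\rho$ simplicial with $\gamma$ an edge path, lift each edge, and join consecutive lifts by simple paths in the connected preimages of the vertices. This gives an arc or a point $\tilde\gamma$ that maps monotonically onto $\gamma$. For any such $\tilde\gamma$, the map $\rho$ extends by $\rho\times\mathrm{id}$ to a collapsible map $K_{\tilde\gamma}\to L_\gamma$.

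\begin{lemma}\label{lem:exp}
A twisted admissible complex $Q$ dominates every expansion of $Q$ attached away from $H$.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:wall} and~\ref{lem:fin}, it suffices to show that every such expansion is the image, under a collapsible map, of a complex obtained from $Q$ by successively attaching fins over generic arcs. Inductively, let $\rho\colon Q'\to L$ be such a map, and let the next fin be attached along $\gamma\subset L$. Take a lift $\tilde\gamma$ as above.

Let $\kappa\colon Q'\to Q'$ be a collapsible map, supported near $\tilde\gamma$, that shrinks a cone neighborhood of each vertex of the edge path $\tilde\gamma$ to that vertex, and projects a product neighborhood of the rest of each edge onto that edge. Choose an arc $\gamma'$ in $\kappa^{-1}(\tilde\gamma)$ as follows. Beside each edge, run parallel to it in an adjacent triangle. Between consecutive edges, follow a simple path in the frontier of the cone, which is a connected graph. If $\tilde\gamma$ is a point, take any short arc in a sheet of the cone.

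The arc $\gamma'$ avoids vertices, tips and free edges of $Q'$, crosses triple lines transversally, and is mapped monotonically onto $\gamma$ by $\rho\kappa$. So there is a collapsible map $Q'_{\gamma'}\to L_\gamma$. If $\gamma'$ has no crossing, prolong it until it has one; the longer fin collapses to the shorter one.
\end{proof}

\subsection{Undoing a crush}

\begin{lemma}\label{lem:uncrush}
Let $Z$ be a collapsible subpolyhedron of a $2$-complex $N$, disjoint from $H$. Then some expansion of $N/Z$, attached away from $H$, dominates $N$.
\end{lemma}

\begin{proof}
First let $A,B$ be \emph{arbitrary} graphs with feet, and let $S$ be any tree with feet. We claim that an expansion of $[A,B]$ dominates $[A,S,B]$ rel $A|B$. Enlarging $A$ and $B$ by initial pieces of the edges in $F$ does not change these chains, so assume that their feet are distinct interior points of edges of $A|B$.

Form $A^+$ from $A$ by adding a copy of $S$ and, for each $f$, an edge between the two feet of $f$. Form $B^+$ from $B$ by adding a node joined to all feet. The added parts are trees $S^+$ and $T^+$ that contain the feet of $A$ and $B$, respectively. Hence
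\[
[A^+,B^+]\ \succeq\ [A^+,S^+,B^+]\ \searrow\ [A,S^+,B]\ \cong\ [A,S,B].
\]
In the last step, the suspensions of the new edges are absorbed into the rectangles. This proves the claim. The expansion $[A^+,B^+]$ is attached at the apex and along short rays in the sheets, with one new sheet along each ray. We call these rays \emph{slits}.

Now triangulate $N$ so that $Z$ collapses simplicially. Then $Z$ is built from a vertex by adding the edges of a spanning tree one at a time, followed by triangles with one new edge each. Let $Z_0\subset\dots\subset Z_r=Z$ be the stages. We construct expansions $N_i$ of $N/Z_i$, with $N_0=N$ and $N_i\succeq N_{i-1}$, such that the added parts meet the image of $Z$ only in the crushed point $v$ and in slits from $v$ inside triangles. Let $E\subset N_{i-1}$ be the image of $Z_i$.

If $E$ is an edge, it has a neighborhood of the form $[A,*,B]$.

Otherwise $E$ is a disc bounded by a loop at $v$, possibly containing slits. Let $u$ be the midpoint of the loop. Prolong the slits in $E$ to $u$ along arcs with disjoint interiors, and prolong their sheets with them. This is an expansion of $N_{i-1}$. Now $E=\Sigma S$, with $S$ an arc and apexes $v,u$, and all other sheets are attached to $E\setminus\{v,u\}$ along full meridians. So $E$ has a neighborhood of the form $[A,S,B]$.

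In both cases, crushing $E$ replaces the neighborhood by $[A,B]$. Applying the claim there gives $N_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:twisted}]
Let $Q=L_0,\dots,L_n=L$ be a sequence of crushes and inverse crushes. Starting with $L_n'=L_n$, we construct expansions $L_i'$ of $L_i$, attached away from $H$, with $L_i'\succeq L_{i+1}'$.

If $L_{i+1}=L_i/Z$, lift the expansion $L_{i+1}'$ through the collapsible map $L_i\to L_{i+1}$. If $L_i=L_{i+1}/Z$, then $L_{i+1}'/Z$ is an expansion of $L_i$, and by Lemma~\ref{lem:uncrush} a further expansion of it dominates $L_{i+1}'$. Finally, $Q\succeq L_0'$ by Lemma~\ref{lem:exp}.
\end{proof}

\section{Zeeman's conjecture}

We first translate Andrews--Curtis moves into crushes. A \emph{punctured cell} is a $2$-cell from whose interior an open disc has been removed, leaving a hole.

\begin{lemma}\label{lem:ac}
Let $K$ consist of a connected finite $2$-dimensional cell complex $K_0$ and some punctured cells attached to its $1$-skeleton, with holes $H$. Suppose that stable Andrews--Curtis moves turn the presentation read from $K_0$ into a presentation with complex $L_0$. Then $K$ is crush equivalent rel $H$ to $L_0$ with punctured cells attached.
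\end{lemma}

\begin{proof}
Crush a spanning tree, so that $K_0$ becomes a presentation complex. We note two kinds of crush equivalence.

The first changes the attaching loop of a cell, punctured or not, by a homotopy in the union of the $1$-skeleton and the other unpunctured cells. In a triangulation of that union, the homotopy is a sequence of steps, each of which changes a subpath inside one closed simplex $Z$. The complexes before and after such a step have the same quotient by $Z$.

The second is an elementary simplicial expansion of a complex $N$ by a simplex $Z$. Here $(N\cup Z)/Z=N/(N\cap Z)$, and $N\cap Z$ is a point or an arc.

A move of type (1) is a change of the first kind, or does not alter the complex. A move of type (2) is an expansion or a collapse. Before such a collapse, we homotope the punctured cells off the generator that is to be removed.
\end{proof}

\begin{theorem}\label{thm:main}
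Zeeman's conjecture is equivalent to the stable Andrews--Curtis conjecture.
\end{theorem}

\begin{theorem}\label{thm:thick}
If a contractible $2$-complex $K$ embeds in a $3$-manifold, then $K\times I$ is collapsible.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:thick}]
The complex $K$ of a balanced presentation of the trivial group is contractible. If $K\times I$ is collapsible, then $K$ $3$-deforms to a point. So Zeeman's conjecture implies the stable Andrews--Curtis conjecture by Theorem~\ref{thm:wright}.

Conversely, let $K$ be contractible, and assume that $K$ is thickenable or that the stable Andrews--Curtis conjecture holds. By Theorem~\ref{thm:reduce} we may take $K$ reduced. We use induction on the number of components of $\Sing(K)$.

Let $P$, $P_0$ and $\hat K_1,\dots,\hat K_m$ be as in Lemma~\ref{lem:core}. Each $\hat K_j$ has fewer singular components than $K$. If $K$ lies in a $3$-manifold, a regular neighborhood of $P_0$ in that manifold is a ball by the Poincar\'e theorem. Coning inside this ball embeds $\bigvee_j\hat K_j$. Hence, under either assumption, all $\hat K_j$ have the Zeeman property by induction, and so does their one-point union. For $m=0$ we read this union as a point. There are three cases.

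\emph{Case 1: the singular set of $P$ is a circle.} Then $P_0$ consists of discs attached to a circle by covering maps. Since $P_0$ is contractible, there is one disc and its covering has degree one. So $P_0$ is a disc, and $K\succeq K/P_0=\bigvee_j\hat K_j$.

In the remaining cases $P$ is admissible.

\emph{Case 2: $P$ is not twisted.} By Lemma~\ref{lem:untwisted}, $K\times I$ maps collapsibly onto $W\cup\bigcup_j(K_j\times I)$, where $W$ is a $3$-ball. The disjoint annuli $c_j\times I\subset\partial W$ bound disjoint slabs $D_j\times I$ in $W$. Each complementary piece is a ball that meets the slabs in disjoint discs. It collapses to these discs together with a cone on one point from each. What remains consists of the collapsible polyhedra $\hat K_j\times I$ and some trees, glued at single points in the pattern of a tree. It is collapsible by (F2).

\emph{Case 3: $P$ is twisted.} Then $K$ is not thickenable, so we are assuming the stable Andrews--Curtis conjecture. The core $P$ is the contractible complex $P_0$ with $m$ punctured cells attached, and $P_0$ gives a balanced presentation of the trivial group. By Lemma~\ref{lem:ac}, $P$ is crush equivalent, rel its holes, to a point with $m$ punctured cells attached. This is the cone over $c_1\cup\dots\cup c_m$. Theorem~\ref{thm:twisted} now gives $K\succeq\bigvee_j\hat K_j$.
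\end{proof}

For a given $K$, the proof needs the Andrews--Curtis property only for the finitely many twisted cores that it meets. It does not show that the Andrews--Curtis property of $K$ alone suffices, and it does not decide either conjecture.

\section{Optimal Morse matchings up to subdivision}

Theorem~\ref{thm:twisted} does not require contractibility. It shows that, for twisted complexes, one interval factor is enough to make Morse matchings see the whole $3$-deformation class.

\begin{theorem}\label{thm:morse}
Let $Q$ be a twisted admissible complex without holes. Some triangulation of $Q\times I$ has a Morse matching with $(c_0,c_1,c_2,c_3)=(1,a,b,0)$ if and only if $Q$ $3$-deforms to the complex of a presentation with $a$ generators and $b$ relators. The triangulation can be chosen to subdivide any given one.
\end{theorem}

The proof is in Appendix~\ref{app:morse}. It has a consequence for the topologically invariant version of the optimal matching problem.

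\begin{problem}[\textsc{Subdivided Morse Matching}]\normalfont\mbox{}\\
\begin{tabular}{ll}
\textsc{Instance}: & A finite simplicial complex $\Delta$ and an integer $k$.\\
\textsc{Question}: & Does some subdivision of $\Delta$ have a Morse matching with at most $k$ critical simplexes?
\end{tabular}
\end{problem}

\begin{theorem}\label{thm:undec}
\textsc{Subdivided Morse Matching} is undecidable for $3$-dimensional complexes, even when $k$ is the sum of the Betti numbers.
\end{theorem}

\begin{proof}
It is undecidable whether a finite presentation $\langle x_1,\dots,x_n\mid r_1,\dots,r_m\rangle$ defines the trivial group~\cite{Rabin}. Since abelianizations are computable, we may assume that the group $G$ is perfect. Add $n$ trivial relators. The resulting complex has Betti numbers $1,0,m$.

Every connected $2$-complex $3$-deforms to a special one~\cite[Section~1.3]{MatveevBook}, which can therefore be found by exhaustive search. In it, take a short arc that crosses a triple line from sheet $2$ into sheet $1$ and then crosses it again into sheet $3$. Attach a fin over this arc. The new bigon is twisted: the side facing the fin continues to the side facing sheet $2$ at one corner, and to the side facing sheet $3$ at the other. We obtain a twisted admissible complex $Q$ without holes. Let $\Delta$ triangulate $Q\times I$, and let $k=m+1$.

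If $G$ is trivial, moves of type (1) turn the added relators into $x_1,\dots,x_n$ and then make all $r_j$ trivial. Moves of type (2) leave no generators and $m$ relators. So $(\Delta,k)$ is a yes-instance by Theorem~\ref{thm:morse}. Conversely, by the Morse inequalities a matching with at most $m+1$ critical simplexes has no critical edge, and then $G$ is trivial.
\end{proof}

\appendix
\newpage
\noindent{\Huge\bf Appendix}

\section{Proof of Lemma~\ref{lem:maps}}\label{app:maps}

We use induction on $\dim Y$; the case of a point is clear. Triangulate so that $f$ is simplicial and $Y$ collapses simplicially. Let $Y\searrow Y_0$ remove a simplex $\sigma$ through its free facet $\tau$. It suffices to show that $X\searrow f^{-1}(Y_0)$.

Star $\tau$ at a point $v$, and subdivide $X$ so that $f$ stays simplicial. Then $\sigma$ is the cone with apex $v$ over the ball $\sigma\cap Y_0$. Let $g\colon f^{-1}(\sigma)\to[0,1]$ be $f$ followed by the cone coordinate, with $v\mapsto0$. The fiber $g^{-1}(0)=f^{-1}(v)$ is collapsible. The fiber $M=g^{-1}(\frac12)$ is the preimage of a ball of smaller dimension, so it is collapsible by induction.

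By (F4), $g^{-1}[\frac13,\frac23]\cong M\times I$, which collapses to its two ends and one arc between them. The regular neighborhood $g^{-1}[0,\frac13]$ of $g^{-1}(0)$ is collapsible, and it is now attached at a single point. Collapse it and the arc. Finally, $g^{-1}[\frac23,1]\searrow g^{-1}(1)\subset f^{-1}(Y_0)$.

For a composition of collapsible maps, apply this result over each point preimage of the second map. An elementary collapse gives a retraction $B^{k-1}\times I\to B^{k-1}$ with interval fibers, and the last assertion follows by composition. \qed

\section{Proof of Theorem~\ref{thm:reduce}}\label{app:reduce}

We use collapses, crushes, passage to blocks, and Lemma~\ref{lem:pleat} with $A$ and $B$ connected. Each operation preserves contractibility of the components and thickenability, and the Zeeman property of its output implies that of its input. We pass to blocks whenever a link is disconnected. Call a point \emph{exceptional} if its link is not $\theta_k$ for any $k\ge1$. There are finitely many such points.

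\paragraph*{Step 1: lowering the degrees}
Let $k$ be the largest degree of a node in the link of an exceptional point, and suppose $k\ge4$. We decrease the number of such nodes without increasing $k$.

Let $w$ be such a node, in the finely subdivided link $\Lambda$ of a point $v$. Let $A_1,\dots,A_r$ be the components of $\Lambda-w$. In each $A_i$ choose a minimal tree $S_i$ containing the neighbors of $w$ that lie in $A_i$. Add to $S_i$ a pendant edge at each of these neighbors. The resulting tree has at most $k$ leaves. So all its degrees are smaller than $k$, unless $r=1$ and it is a subdivided star. Call $w$ \emph{parallel} if this exception occurs for every choice of the trees.

Suppose that $w$ is parallel. Then $k$ internally disjoint paths join $w$ to another node $w'$, which also has degree $k$. No path in $\Lambda-\{w,w'\}$ connects two of them, for rerouting along a shortest such path would give a tree that is not a star. Hence $\Lambda-\{w,w'\}$ has $k$ components, each joined to $w$ and to $w'$ by one edge. For each component $A$ in turn, let $B$ be the rest of the current link, and replace $[A,B]$ by $[A,*,B]$. This moves $A$ into the link of a new point without changing any degree. At the end, $w$ and $w'$ lie in a link $\theta_k$, so they are no longer counted.

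Suppose that $w$ is not parallel, and choose the $S_i$ accordingly. For each $i$ in turn, replace $[A_i,B]$ by $[A_i,S_i,B]$, where $B$ is the rest of the current link. All new nodes have degree less than $k$. Afterwards, the link containing $w$ consists of $w$ joined to the forest $\bigsqcup S_i$.

The $k$-fold line $e$ that starts at $w$ ends at a node $\bar w$ in the link of an exceptional point. This is a different point, since $w$ is now the only node of degree $k$ in its link. If $\bar w$ is parallel, the previous argument lowers the count. Otherwise, treat $\bar w$ as we treated $w$, and then crush $e$. The new link consists of the two forests joined by $k$ edges. All its degrees are less than $k$, so the count has dropped.

Repeating this, we arrange that the links of all exceptional points have maximum degree at most three.

\paragraph*{Step 2: separating disjoint cycles}
Suppose that a link $\Lambda$ contains disjoint cycles $C$ and $C'$. Let $B$ be the component containing $C'$ after the nodes of $C$ are deleted, and let $A$ be the subgraph induced on all other nodes. Both are connected, and $\Lambda=A|B$. Choose spanning trees $S\subset A$ and $T\subset B$, and pleat. The three new links $A|T$, $T|S$ and $S|B$ are subgraphs of $\Lambda$ with smaller first Betti number. So after finitely many steps no link contains two disjoint cycles.

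\paragraph*{Step 3: removing free edges}
Collapse until no free face remains, and pass to blocks. Each link is now a connected subgraph of an earlier link and has no leaves. It is therefore $\theta_k$ with $k\ge2$, or a cubic graph without two disjoint cycles.

Such a cubic graph is $\theta$, $K_4$ or $K_{3,3}$. To see this, exclude $\theta$ and take a shortest cycle, of length $g$. It has no chord, and its complement is a nonempty forest, with $t\ge1$ components. Counting edges shows that the forest has $g-2t$ nodes, so $g\ge3$. Some node of the forest has two neighbors on the cycle, so $g\le g/2+2$ and $g\le4$. The cases $g=3$ and $g=4$ give $K_4$ and $K_{3,3}$.

\paragraph*{Step 4: removing $K_{3,3}$}
Write $K_{3,3}=A|B$, where $A$ is a $4$-cycle and $B$ is the opposite edge. Let $S$ be $A$ without one edge. The chain $[A,S,B]$ has two exceptional points. The link $S|B$ is $K_4$, and the link $A|S$ is the triangular prism. Write the prism as $A'|B'$ with $A'$ and $B'$ its two triangles. Replacing its cone by $[A',*,B']$ gives two points with link $K_4$. All other new points have link $\theta_2$ or $\theta_3$. Every component is now reduced. \qed

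\section{Proofs of Lemmas~\ref{lem:copy} and~\ref{lem:slide}}\label{app:moves}

\paragraph*{Copying}
Let $Y$ be a tripod with legs of length $3$, and let $|y|$ denote the distance from its center. Let $G\subset Y$ be a subtree containing the center, and put $G'=\{y\in G:|y|\le1\}$. Let $N$ be $Y\times[-2,2]$, with coordinates $(y,x)$, together with a fin over $G\times\{0\}$, with coordinates $(y,z)$. Let $N'$ be $N$ with a second fin over $G'\times\{1\}$. We show that $N\succeq N'$ rel the set $\partial N$ of points of $N$ with $|y|=3$, $|x|=2$ or $z=1$.

Choose a function $\lambda$ on the fin, with values in $[0,\frac23]$, that vanishes on $\partial N$ and equals $\frac23$ where $|y|\le2$ and $z\le\frac13$. In the product of the fin with $I$, collapse vertically onto
\[
\{z=0\}\ \cup\ \{t\ge\lambda\}\ \cup\ \{y\in G',\ z\le\tfrac13\}.
\]
Then remove $\{y\in G',\ 0<z\le\frac13,\ \frac13<t<\frac23\}$ by collapsing in the $z$-direction. Two disjoint pieces remain attached to $Y\times[-2,2]\times I$: the piece $\{t\ge\lambda\}$, and a small piece attached along $G'\times\{0\}\times[0,\frac13]$.

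A homeomorphism supported in $\{|y|<2,\ |x|<2,\ t<\frac12\}$ moves the second attaching region to $G'\times\{1\}\times[0,\frac13]$ and leaves the first in place. Choose functions $0\le\lambda<\mu\le1$ on $N'$ such that $(\lambda,\mu)$ equals $(\lambda,1)$ on the old fin, $(0,\frac13)$ on the new fin, and $(0,1)$ on $\partial N$. A vertical collapse of $Y\times[-2,2]\times I$ now leaves $\{\lambda\le t\le\mu\}\cong N'\times I$.

Taking $G=\{|y|\le1\}$ duplicates a wall. For the second assertion, name the nodes of $K_4$ so that the given line is $1$ and the prescribed sheets are $13$ and $14$. The cone over $K_4$ without the edge $34$ is $Y\times[-2,2]$, and the sheet $34$ is a fin over a path $G$ through two legs. Copying this fin in the direction of line $1$ gives the required crossing. \qed

\paragraph*{Sliding}
The link of $v$ in $Q_\gamma$ is $\Lambda\cup\alpha$, where $\alpha$ is the cone over $q$ and the $p_i$. Write it as $A|B$. Here $B$ is the segment from $q$ to $w$, and $F$ consists of the four short edges that leave $B$ along $\alpha,a,b,c$.

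Let $S\subset A$ consist of the part of the $\theta$-subgraph that lies in $A$, together with the path in $\alpha$ from its foot to $p_i$. This is a tree whose leaves are the four feet. It has two branch points. The legs of $\alpha$ and $b$ meet at $s_1=p_i$. The legs of $a$ and $c$ meet at the second trivalent node $s_2$ of the $\theta$-subgraph. By Lemma~\ref{lem:pleat} we may replace $[A,B]$ with $[A,S,B]$. Absorbing the legs into the rectangles, we regard $S$ as the edge $s_1s_2$. Let $v_1$ and $v_2$ be the two junctions.

Omit the rectangle of $\alpha$ and the cone over $\alpha\cap A$ for a moment. What remains has link $\Lambda$ at $v_1$ and link $\theta$ at $v_2$. A triple line runs from $v_1$ along the meridian of $s_2$ to $v_2$, and from there to $w$. Its three sheets are the rectangle of $a$ together with $CB$, the rectangle of $b$ together with $\Sigma S$, and the rectangle of $c$. So this part is homeomorphic to $C\Lambda$ rel $\Lambda$, with apex $v_1$.

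The omitted part is a fin. Its branches towards the $p_i$ are unchanged. Its last branch leaves $v_1$ along the meridian of $s_1$, which lies in sheet $b$. It crosses the triple line at $v_2$ and continues in sheet $a$ through $q$ to its free end. Shorten this branch so that it ends before $v_2$. The result is $Q_{\gamma'}$. \qed

\section{Proof of Theorem~\ref{thm:morse}}\label{app:morse}

Suppose that such a matching exists. All tetrahedra are matched, so they can be collapsed in the order given by the matching. This leaves a $2$-complex with a matching of type $(1,a,b)$. Passing to its Morse complex~\cite{Forman} uses collapses and homotopies of the attaching maps of cells of dimension at most two. All of these are $3$-deformations.

Conversely, let $Q$ $3$-deform to a presentation complex $L$ with $a$ edges and $b$ two-dimensional cells. By Theorem~\ref{thm:wright}, Lemma~\ref{lem:ac} and Theorem~\ref{thm:twisted}, there is a collapsible map $f\colon X=Q\times I\to L$.

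By (F4), each $2$-cell of $L$ contains a small disc $D$ with $f^{-1}(D)\cong M\times D$, where $M$ is collapsible. Collapse $M\times D$ onto $M\times\partial D\cup\{p\}\times D$ for a point $p\in M$, and remove the interior of the disc $\{p\}\times D$. What is left is the preimage of $L$ with $b$ open discs removed. It therefore maps collapsibly onto the $1$-skeleton of $L$. Repeat the argument with a small arc in each of the $a$ edges. What is left then maps collapsibly onto a tree, and so it is collapsible by Lemma~\ref{lem:maps}.

We have reduced $X$ to a point by collapses and by removing $b$ open discs and $a$ open arcs. By (F1), any triangulation of $X$ has a subdivision in which all stages are subcomplexes and all collapses are simplicial. A triangulated disc or arc with one top simplex removed collapses to its boundary. Hence each disc contributes one critical triangle, each arc contributes one critical edge, and the last vertex is the only other critical simplex. \qed

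\end{document}
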